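# Sparse graphs of small bandwidth have Ramsey number at most (χ + o(1))n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Allen, Brightwell and Skokan proved that an $n$-vertex graph $H$ of bounded degree and sublinear bandwidth has Ramsey number at most $(2\chi(H)+4)n$. They raised the problem of improving this to $(\chi(H)+C)n$. We prove the optimal bound $(\chi(H)+o(1))n$, assuming only bounded arrangeability in place of bounded degree. In particular, for every $k\ge2$ the $k$th powers of the $n$-vertex path and cycle have Ramsey number $(k+1+o(1))n$. For planar graphs of bounded degree, we improve the known bound $12n$ to the optimal $(4+o(1))n$.

## 1. Introduction

Let $R(H_1,H_2)$ be the least $N$ such that every red/blue colouring of the edges of $K_N$ contains a red $H_1$ or a blue $H_2$. Write $R(H)=R(H,H)$. A graph has *bandwidth* at most $b$ if its vertices can be numbered $1,\dots,n$ so that $|i-j|\le b$ for every edge $ij$. We write $P_n^k$ and $C_n^k$ for the $k$th powers of the $n$-vertex path and cycle.

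### Previous results

Every $n$-vertex graph $H$ of maximum degree $\Delta$ has $R(H)\le 2^{O(\Delta)}n$ (Draganić and Sudakov [8]). The exponential dependence on $\Delta$ is necessary (Graham, Rödl and Ruciński [10]). Much more is known when the degree is bounded and the bandwidth is $o(n)$.

* Mota, Sárközy, Schacht and Taraz [16] proved the sharp bound $R(H)\le(1+o(1))\max\{2t_1+t_2,2t_2\}$ for bipartite $H$ with parts of sizes $t_1\le t_2$.
* Allen, Brightwell and Skokan [1] proved $R(H)\le(2\chi(H)+4)n$, and raised the problem of proving $R(H)\le(\chi(H)+C)n$. For $k\ge2$ they showed
$$(k+1)n-O_k(1)\le R(P_n^k)\le\Big(2k+2+\frac2{k+1}+o(1)\Big)n,$$
and suggested that their lower bound is tight.
* Allen, Mergoni Cecchelli, Roberts and Skokan [2] determined $R(P_n^2)$ and $R(C_{3n}^2)$ for large $n$. They also proved $R(H)\le(9+o(1))m$ when $H$ has a proper 3-colouring with classes of size at most $m$.
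* The bound in [1] gives $R(H)\le12n$ for large planar graphs of bounded degree. Böttcher, Taraz and Würfl [6] extended this to almost all planar graphs.

To my knowledge, the factor of about two in [1] has not been improved for $P_n^k$ for any $k\ge3$.

### New results

Following Chen and Schelp [7], call a graph *$a$-arrangeable* if its vertices can be ordered so that, for each vertex $y$, the later neighbours of $y$ together have at most $a$ neighbours among $y$ and the vertices before $y$. Graphs of maximum degree $\Delta$ are $(\Delta^2-\Delta+1)$-arrangeable. In such an order each vertex has at most $a$ earlier neighbours, so the chromatic number is at most $a+1$.

**Theorem 1.** *For every $a\in\mathbb N$ and $\gamma>0$ there are $\beta>0$ and $n_0$ such that every $a$-arrangeable graph $H$ on $n\ge n_0$ vertices with bandwidth at most $\beta n$ satisfies*
$$R(H)\le(\chi(H)+\gamma)n.$$

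We prove a more general statement. Call an $n$-vertex graph $H$ *$(p,\beta)$-splittable* if it has a proper colouring $\kappa:V(H)\to\{0,1,\dots,p\}$ and a vertex set $S\supseteq\kappa^{-1}(0)$ such that

* every component of $H-S$ has at most $\beta n$ vertices, and
* at most $\beta n$ vertices lie within distance $1/\beta$ of $S$.

Here $0<\beta<1$. Such a graph has maximum degree at most $2\beta n$.

**Theorem 2.** *For all integers $p,q\ge2$ and $a\ge1$ and every $\gamma>0$, there are $\beta>0$ and $m_0$ with the following property. If $m\ge m_0$ and $N\ge(pq+\gamma)m$, then every red/blue colouring of $K_N$ contains*

* *a red copy of every $a$-arrangeable $(p,\beta)$-splittable graph on at most $pm$ vertices, or*
* *a blue copy of every $a$-arrangeable $(q,\beta)$-splittable graph on at most $qm$ vertices.*

**Corollary 3.**

(a) *For fixed $k\ge2$, both $R(P_n^k)$ and $R(C_n^k)$ equal $(k+1+o(1))n$, with no divisibility condition on $n$.*

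(b) *For fixed $p,q\ge3$, we have $R(P_{pm}^{p-1},P_{qm}^{q-1})=(pq+o(1))m$.*

(c) *Every $n$-vertex planar graph of maximum degree $n^{o(1)}$, and hence almost every planar graph, has Ramsey number at most $(4+o(1))n$. The constant $4$ is optimal already for maximum degree $6$.*

(d) *Fix $\Delta\ge3$. Let $H$ be connected, with $n$ vertices, maximum degree at most $\Delta$ and bandwidth $o(n)$. Then $R(H)\le(\Delta+o(1))n$. If $\chi(H)\ge3$ and some proper $\chi(H)$-colouring has a class of size $o(n)$, then $R(H)=(\chi(H)-1+o(1))n$.*

By (a), Theorem 1 is best possible for every chromatic number at least three. The results are asymptotic: we do not determine $R(P_n^k)$ exactly.

### Method and tools

We use the strategy of [16], which builds on Łuczak's connected matchings [14]. One cuts $H$ into small pieces, distributes them over a connected structure in the reduced graph so that their imbalances cancel, and links them by walks. Section 4 does this with a connected fractional clique tiling in place of a connected matching.

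The main new step is to find such a tiling of optimal size (Sections 2 and 3). We start from a partition into monochromatic cliques, as in [1, 2]. We then show by averaging that an edge between a red clique and a blue clique is useful whichever colour it has.

Besides Ramsey's theorem, linear programming duality and Hoeffding's inequality, Theorem 2 uses two known results. A pair of disjoint $L$-sets is *$\varepsilon$-regular* if its density differs by at most $\varepsilon$ from the density between any two subsets, one on each side, of size at least $\varepsilon L$.

**Szemerédi's regularity lemma.** *For all $\varepsilon>0$ and $k_0$ there is $K$ such that every graph on $N\ge K$ vertices has disjoint vertex sets $V_1,\dots,V_k$, with $k_0\le k\le K$, of equal size $L\ge(1-\varepsilon)N/k$, for which all but at most $\varepsilon k^2$ pairs are $\varepsilon$-regular.*

**Erdős's box theorem [9].** *Fix $M,s\in\mathbb N$ and $\delta>0$. If $T$ is large and $|P_1|=\dots=|P_M|=T$, then every subset of $P_1\times\dots\times P_M$ of size at least $\delta T^M$ contains a product $S_1\times\dots\times S_M$ with all $|S_i|=s$.*

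## 2. A weighted Ramsey theorem

Fix $p,q\ge2$. A *template* is a finite set $V$ with weights $w:V\to(0,\infty)$ in which each pair of distinct vertices, and the loop at each vertex, is coloured red or blue. The weight of a set is the sum of the weights of its elements.

A *red $j$-clique* is a multiset of $j$ vertices in which any two members are joined in red. In particular, a repeated vertex must have a red loop. Two red $p$-cliques are *adjacent* if they share $p-1$ members, counted with multiplicity. A *red component* is a connected component of the set of red $p$-cliques under this adjacency. It is *flexible* if it contains the $p$-subcliques of some red $(p+1)$-clique. Blue components are defined in the same way, with $q$ in place of $p$.

A *fractional tiling* in a component $\mathcal C$ is a function $\lambda:\mathcal C\to[0,\infty)$ such that
$$\sum_{Q\in\mathcal C}\lambda(Q)\operatorname{mult}_Q(v)\le w(v)\qquad\text{for all }v\in V.$$
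Let $\nu(\mathcal C)$ be the maximum of $\sum_Q\lambda(Q)$. We use the same terms for edge-coloured simple graphs. There all weights are $1$ and all cliques are sets.

**Lemma 4.** *Every template with $w(V)>pq$ has a flexible component $\mathcal C$ with $\nu(\mathcal C)\ge1$.*

*Proof.* Suppose that every flexible component has $\nu<1$. We show that $w(V)\le pq$. Call a random clique *admissible* if every vertex $v$ has expected multiplicity at most $w(v)$ in it. By assumption, no flexible component supports an admissible random clique.

Every definition and statement below has a mirror image, obtained by exchanging the colours and exchanging $p$ with $q$.

**Step 1: classes and transversals.** Let $A$ and $B$ be the sets of vertices with red and blue loops, respectively. For $v\in A$, let $\mathcal C(v)$ be the red component containing the clique made of $p$ copies of $v$. It is flexible. It contains every red $p$-clique that includes $v$, since the other members can be replaced by $v$ one at a time.

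Partition $A$ into *red classes* according to $\mathcal C(v)$, and write $\mathcal C(X)$ for the component of a class $X$. Two vertices of $A$ joined in red lie in a common red $p$-clique, and hence in the same class. So all edges between different red classes are blue. Likewise, $B$ is partitioned into *blue classes*, with only red edges between them.

A class $X$ is *small* if $w(X)<1$, and *large* otherwise. For $v\in X$ put
$$\mu(v)=\frac{w(v)}{\max\{1,w(X)\}}.$$
Thus $\mu\le w$ and $\mu(X)=\min\{1,w(X)\}$. Averages over a class are always weighted by $w$, or equivalently by $\mu$.

A *transversal* in $B$ is a subset with at most one vertex in each blue class. Every transversal is a red clique. We use a standard rounding fact.

**(T)** *If $\mu':B\to[0,\infty)$ gives each blue class weight at most $1$, then there is a random transversal $K$ with $\Pr(z\in K)=\mu'(z)$ for all $z\in B$ and $|K|\in\{\lfloor\mu'(B)\rfloor,\lceil\mu'(B)\rceil\}$.*

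To see this, lay out consecutive half-open intervals of lengths $\mu'(z)$, class by class. Select those that meet $\xi+\mathbb Z$, where $\xi$ is uniform in $[0,1)$.

Suppose there are at least $p$ blue classes. Then all transversals of size $p$ lie in one red component $\mathcal T$. Indeed, to move from $K$ towards $K'$, insert some $z\in K'\setminus K$. Delete the old member in the class of $z$ if there is one, and otherwise any member of $K\setminus K'$.

Call a red class $X$ *special* if $\mathcal T$ exists and $\mathcal C(X)=\mathcal T$. At most one red class is special.

**(N)** *If there are at least $p$ blue classes, then each vertex of a non-special red class has red neighbours in at most $p-2$ blue classes.*

Otherwise the vertex forms a red $p$-clique with a transversal of size $p-1$, and this clique is adjacent to a transversal of size $p$.

If $\mu(B)\ge p$, then (T) applied to $p\mu/\mu(B)$ gives an admissible random clique in $\mathcal T$, so $\mathcal T$ is not flexible. But $\mathcal T$ is flexible if there are more than $p$ blue classes, or if there is a special red class. Using also the mirror image, we get
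$$\tau:=p-\mu(B)\ge0,\qquad \sigma:=q-\mu(A)\ge0,$$
and $\tau>0$ if there is a special red class.

**Step 2: bounding one class.**

**(A)** *Let $X$ be a red class. Suppose that for each $v\in X$ we have a random clique $Q_v\in\mathcal C(X)$, made of copies of $v$ and vertices of $B$, in which each $z\in B$ has expected multiplicity at most $\mu(z)$. Let $\ell(v)$ be the expected multiplicity of $v$ in $Q_v$. Then $w(X)$ is at most the average of $\ell$ over $X$.*

Each $\ell(v)$ is positive, since otherwise $Q_v$ is admissible. Put $Z=\sum_{v\in X}w(v)/\ell(v)$. If $Z\ge1$, then choosing $v$ with probability $w(v)/(Z\ell(v))$ and taking $Q_v$ gives an admissible random clique. So $Z<1$. By Cauchy–Schwarz,
$$w(X)^2\le Z\sum_{v\in X}w(v)\ell(v)\le\sum_{v\in X}w(v)\ell(v),$$
which proves (A).

For $v\in A$, let $d(v)$ be the $\mu$-weight of its red neighbours in $B$. Let $h(X)$ be the average of $p-d(v)$ over $X$.

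Take $K$ from (T) with $\mu'=\mu$, so that $|K|\le p$. Let $Q_v$ consist of the red neighbours of $v$ in $K$, completed to a $p$-clique by copies of $v$. Then $Q_v\in\mathcal C(v)$ even if no copy of $v$ is needed, because adding $v$ to $Q_v$ gives a red $(p+1)$-clique. Here $\ell(v)=p-d(v)$, so (A) gives
$$w(X)\le h(X).\tag{1}$$

**Step 3: adding the two colours.** Define
$$D_A=\sum_{X\text{ red class}}\big(w(X)-\mu(X)h(X)\big),$$
and let $D_B$ be its mirror image. Give each edge $vz$ with $v\in A$ and $z\in B$ the mass $\mu(v)\mu(z)$. Then $D_A$ equals $w(A)-p\mu(A)$ plus the total mass of the red edges. Similarly, $D_B$ equals $w(B)-q\mu(B)$ plus the total mass of the blue edges. The two masses sum to $\mu(A)\mu(B)$, so
$$w(V)=pq-\sigma\tau+D_A+D_B.\tag{2}$$
It remains to prove that $D_A+D_B\le\sigma\tau$.

**Step 4: the structure when $D_A>0$.** Assume in this step and the next that $D_A>0$.

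By (1), large classes contribute at most zero to $D_A$. A small class contributes $w(X)(1-h(X))$, and $h(X)\ge\tau$. Hence $\tau<1$, so there are at least $p$ blue classes. By (N), every non-special red class has $h(X)\ge2$. So there is a special red class $X_0$, it is small, and $0<\tau<1$.

Let $x=w(X_0)$, and let $u$ be the total weight of the other small red classes. Then
$$0<D_A\le x\big(1-h(X_0)\big)-u.\tag{3}$$
By (1) and (3) we have $u<x(1-x)$, so $0<x+u<1$. The number $\mu(A)=q-\sigma\le q$ equals $x+u$ plus the number of large red classes. Consequently:

**(S)** *We have $\sigma\ge1-x-u$. If $\sigma<1$, then $\sigma=1-x-u$ and there are exactly $q-1$ large red classes.*

**Step 5: a better bound for the special class.** Put $t=1-\tau$, so that $\mu(B)=p-1+t$. For each blue class $Y$ let
$$b_Y=\max\{0,\mu(Y)-t\}/\tau.$$
Since $\mu(Y)\le1$, we have $b_Y\le\mu(Y)\le1$. Also $\sum_Yb_Y\le p-1$. This is clear if at most $p-1$ terms are positive. Otherwise the sum is at most $(p-1+t-pt)/\tau=p-1$.

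We can therefore choose a weighting $\mu^-$ of $B$ with
$$0\le\mu^-\le\mu,\qquad\mu^-(B)=p-1,\qquad\mu^-(Y)\ge b_Y\ \text{ for every blue class }Y.$$
Then $\mu^+=(\mu-\tau\mu^-)/t$ is nonnegative on $B$, has total weight $p$, and gives each blue class weight at most $1$. By (T), the weightings $\mu^-$ and $\mu^+$ give random transversals $K^-$ and $K^+$ of sizes exactly $p-1$ and $p$.

For $v\in X_0$ define $Q_v$ as follows.

* With probability $t$, take $K^+$. It lies in $\mathcal T=\mathcal C(X_0)$.
* With probability $\tau$, take the red neighbours of $v$ in $K^-$, completed by copies of $v$.

Each $z\in B$ has expected multiplicity at most $t\mu^+(z)+\tau\mu^-(z)=\mu(z)$. Let $g$ be the average, over $v\in X_0$, of the $\mu^-$-weight of the blue neighbours of $v$ in $B$. Then (A) gives $x\le\tau(1+g)$. Considering the cases $x\le\tau$ and $x>\tau$ separately, we deduce
$$x-xg\le\tau.\tag{4}$$

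Let $E\ge0$ be the sum of $\mu(v)(\mu(z)-\mu^-(z))$ over the blue edges $vz$ with $v\in X_0$ and $z\in B$. The number $p-d(v)$ equals $\tau$ plus the $\mu$-weight of the blue neighbours of $v$ in $B$. Hence $xh(X_0)=x\tau+xg+E$, and (3) becomes
$$D_A\le x-x\tau-xg-u-E.$$
Dropping the terms $-xg$ and $-u$ gives
$$D_A\le tx-E.\tag{5}$$
Using (4) and (S) instead gives
$$D_A\le\tau(1-x-u)-tu-E\le\sigma\tau-tu-E.\tag{6}$$

**Step 6: conclusion.** If at most one of $D_A,D_B$ is positive, then (6), its mirror image and $\sigma\tau\ge0$ give $D_A+D_B\le\sigma\tau$.

Suppose both are positive. Let $Y_0,y,u',s,E'$ be the mirror images of $X_0,x,u,t,E$. Now $\sigma,\tau<1$, so (S) and its mirror image give
$$s=1-\sigma=x+u,\qquad t=1-\tau=y+u'.$$
Moreover, there are exactly $p-1$ large blue classes. Each has $b_Y=1$, so $\mu^-$ vanishes on the small class $Y_0$. Thus $E$ is at least the mass of the blue edges between $X_0$ and $Y_0$. Likewise, $E'$ is at least the mass of the red edges between them. Hence $E+E'\ge xy$.

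Adding (5), (6) and their mirror images gives
$$2(D_A+D_B)\le2\sigma\tau+(y+u')(x-u)+(x+u)(y-u')-2xy=2\sigma\tau-2uu'.$$
So $D_A+D_B\le\sigma\tau$ in all cases, and (2) gives $w(V)\le pq$. ∎

## 3. Almost complete graphs

A reduced graph has no loops and may have missing edges. We handle both issues by sampling a template from it.

**Lemma 5.** *Let $p,q\ge2$ and $0<\eta<\theta:=1/(pq)$. There are $\varepsilon>0$ and $k_0$ such that every red/blue coloured graph $\Gamma$ on $k\ge k_0$ vertices with at most $\varepsilon k^2$ non-edges has a flexible component $\mathcal C$ with $\nu(\mathcal C)\ge(\theta-\eta)k$.*

*Proof.* Put $r=\max\{p,q\}$. Choose $M$ so that $r\le\eta M/4$ and $3M^re^{-\eta^2M/8}\le1/4$. Then choose $T\ge r+1$ large, and finally choose $\varepsilon$ small and $k_0$ large.

Suppose the conclusion fails. By linear programming duality, each flexible component $\mathcal C$ has a function $\varphi_{\mathcal C}:V(\Gamma)\to[0,1]$ with
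$$\sum_{v\in Q}\varphi_{\mathcal C}(v)\ge1\ \text{ for all }Q\in\mathcal C,\qquad\sum_{v\in V(\Gamma)}\varphi_{\mathcal C}(v)<(\theta-\eta)k.$$

By Ramsey's theorem, all but at most $4^T$ vertices can be partitioned into monochromatic cliques of size $T$, provided we temporarily colour the non-edges red. Discard the cliques that contain a non-edge. To control how many are discarded, we perform the partition locally, as follows.

First split the vertices at random into groups of a fixed size $T'\gg4^T/\eta$, leaving fewer than $T'$ vertices over. The expected proportion of groups containing a non-edge is $O(\varepsilon T'^2)$. Fix a splitting for which the proportion is at most its expectation, and discard those groups. In each remaining group, cover all but at most $4^T$ vertices by disjoint monochromatic $T$-cliques.

Call these cliques *blocks*, and let $U$ be their union. Taking $T'$ large, then $\varepsilon$ small and $k_0$ large, makes $|U|/k$ as close to $1$ as we wish. In particular, we may assume that $|U|\ge k/2$ and that every $\varphi_{\mathcal C}$ has average at most $\theta-3\eta/4$ on $U$. Each block determines one flexible component in its own colour.

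A tuple $(v_1,\dots,v_M)\in U^M$ *sees* a component if that component is determined by the block of some $v_i$, or contains a clique formed by entries of the tuple. Call the tuple *good* if

1. its entries lie in distinct blocks, with no non-edges between these blocks, and
2. $\sum_i\varphi_{\mathcal C}(v_i)\le(\theta-\eta/4)M$ for every flexible component $\mathcal C$ that it sees.

Choose a tuple uniformly at random. Condition 1 fails with probability at most $M^2(T/k+4\varepsilon T^2)\le1/4$.

There are at most $M+M^p+M^q\le3M^r$ ways to see a component. In each, the component is determined by at most $r$ specified entries. Condition on those entries, which contribute at most $r\le\eta M/4$ to the sum. By Hoeffding's inequality, the other entries contribute more than $(\theta-\eta/2)M$ with probability at most $e^{-\eta^2M/8}$. So condition 2 fails with probability at most $1/4$.

At least half of all tuples are therefore good. Hence there are blocks $P_1,\dots,P_M$ such that at least half of the tuples in their product are good. At least $2^{-M^2}T^M$ of these good tuples induce the same colouring of the pairs of $[M]$. By the box theorem, there are sets $S_i\subseteq P_i$ of size $r+1$ such that every tuple in $\prod_iS_i$ is good and each pair $(S_i,S_j)$ is complete and monochromatic.

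Form a template on $[M]$ with these colours, giving the loop at $i$ the colour of $P_i$. Give every vertex the weight $w_0=1/((\theta-\eta/8)M)$. The total weight exceeds $pq$, so Lemma 4 gives a flexible component $\mathcal D$, say red, with $\nu(\mathcal D)\ge1$.

A *lift* of a clique $Q$ of the template is obtained by choosing $\operatorname{mult}_Q(i)$ distinct vertices from each $S_i$. Two lifts of the same red $p$-clique are connected by exchanging one vertex at a time, and adjacent cliques have adjacent lifts. So all lifts of members of $\mathcal D$ lie in one red component $\mathcal C$ of $\Gamma$. It is flexible, since red $(p+1)$-cliques also lift.

Every tuple in $\prod_iS_i$ sees $\mathcal C$. To check this, take $Q\in\mathcal D$. If $Q$ has no repeated member, then the tuple contains a lift of $Q$. If $Q$ repeats $i$, then $i$ has a red loop and $\mathcal D$ contains the clique made of $p$ copies of $i$. In that case $P_i$ determines $\mathcal C$.

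Let $\psi(i)$ be the average of $\varphi_{\mathcal C}$ on $S_i$. Averaging over lifts gives $\sum_i\operatorname{mult}_Q(i)\psi(i)\ge1$ for all $Q\in\mathcal D$. Averaging condition 2 over $\prod_iS_i$ gives $\sum_i\psi(i)\le(\theta-\eta/4)M$. Therefore
$$1\le\nu(\mathcal D)\le w_0\sum_i\psi(i)<1,$$
a contradiction. ∎

## 4. Balancing and linking the pieces

The next lemma is our version of the balancing and linking argument of [16]. Permuting colour classes by means of one spare vertex is an idea from Böttcher, Schacht and Taraz [5].

**Lemma 6.** *For all $p\ge2$, $K\in\mathbb N$ and $\eta>0$ there is $\beta>0$ with the following property. Let $\Gamma$ be a graph on at most $K$ vertices with a flexible component $\mathcal C$ of $p$-cliques. Every $(p,\beta)$-splittable graph $H$ on $n$ vertices has a homomorphism $f:H\to\Gamma$ such that, for all $i\in V(\Gamma)$ and $y\in V(H)$,*
$$|f^{-1}(i)|\le\frac{(1+\eta)n}{p\,\nu(\mathcal C)}\qquad\text{and}\qquad|f(N_H(y))|\le p+2.$$

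*Proof.* Take $\beta<\min\{K^{-p},\ \eta/(2K),\ \eta^2/(4K^3)\}$. Let $\lambda$ be a fractional tiling of size $\nu=\nu(\mathcal C)$. Let $\{z_0,\dots,z_p\}$ be a clique witnessing flexibility, and put $O=(z_1,\dots,z_p)$.

Consider the orderings of members of $\mathcal C$, with a *step* changing one coordinate. From any such ordered clique, a path in $\mathcal C$ leads to some ordering of $\{z_1,\dots,z_p\}$. There, any two coordinates can be swapped in three steps using $z_0$. So for each ordered clique $Q$ we can fix a sequence
$$O=Q^1,Q^2,Q^3,\dots$$
in which consecutive terms differ in at most one coordinate and $Q^j=Q$ for $j\ge K^p$. Put also $Q^\infty=Q$.

Let $\kappa$ and $S$ witness splittability. Independently for each component $J$ of $H-S$, choose a clique from the distribution $\lambda/\nu$ and order it uniformly at random. Call the result $Q_J$. For $x\in S$, put $f(x)=z_{\kappa(x)}$. For $x\in J$ at distance $j$ from $S$, let $f(x)$ be coordinate $\kappa(x)$ of $Q_J^j$.

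Both ends of an edge meeting $S$ are mapped by the rule $x\mapsto z_{\kappa(x)}$, so that edge is preserved. The ends of an edge inside $J$ use different coordinates of two ordered cliques that differ in at most one coordinate. Their images are therefore distinct members of one of these two cliques. So $f$ is a homomorphism.

The neighbours of any vertex are mapped into three consecutive cliques of one sequence, or into $\{z_0,\dots,z_p\}$ and at most one further vertex. Hence $|f(N_H(y))|\le p+2$.

Let $X_i$ count the vertices $x\notin S$ for which coordinate $\kappa(x)$ of $Q_J$ equals $i$, where $J$ is the component of $x$. Each $x$ is counted with probability at most $1/(p\nu)$. Thus
$$\mathbb EX_i\le\frac n{p\nu},\qquad\operatorname{Var}X_i\le\sum_J|J|^2\le\beta n^2.$$
By Chebyshev's inequality, with positive probability $X_i\le n/(p\nu)+\eta n/(2K)$ for all $i$. At most $\beta n$ vertices lie within distance $K^p$ of $S$, so
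$$|f^{-1}(i)|\le X_i+\beta n\le\frac n{p\nu}+\frac{\eta n}K.$$
Since $p\nu\le K$, the lemma follows. ∎

## 5. An embedding lemma

We need an almost-spanning blow-up lemma in which $\varepsilon$ does not depend on the number of clusters. Lee [13] proved one for bounded degree, and a spanning blow-up lemma for arrangeable graphs is in [3]. We prove the version we need by tracking pairs of candidate sets, a technique of Komlós, Sárközy and Szemerédi [12].

**Lemma 7.** *For all $a,D\in\mathbb N$ and $0<\eta<1$ there are $\varepsilon>0$ and $L_0$ with the following property. Let $V_1,\dots,V_k$ be disjoint sets of $L\ge L_0$ vertices in a graph $G$. Let $\Gamma$ be a graph on $[k]$ such that $(V_i,V_j)$ is $\varepsilon$-regular of density $d_{ij}\ge1/2$ whenever $ij\in E(\Gamma)$. Suppose that $H$ is $a$-arrangeable, that $\Delta(H)\le\varepsilon L$, and that $f:H\to\Gamma$ is a homomorphism with*
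$$|f^{-1}(i)|\le(1-\eta)L\quad\text{and}\quad|f(N_H(y))|\le D\qquad\text{for all }i,y.$$
*Then $G$ contains $H$.*

*Proof.* Put $c=2^{-a}\eta/8$. Take $\varepsilon$ and $1/L_0$ sufficiently small in terms of $a,D,c$. Write $W_i=f^{-1}(i)$, and reserve sets $Z_i\subseteq V_i$ with $\eta L/3\le|Z_i|\le\eta L/2$.

Regularity gives the following fact, which is trivial when $|Y|\le\varepsilon L$.

**(R)** *If $ij\in E(\Gamma)$ and $Y\subseteq V_i$, then all but at most $2\varepsilon L$ vertices $v\in V_j$ satisfy $\big||N_G(v)\cap Y|-d_{ij}|Y|\big|\le\varepsilon L$.*

We embed $H$ in its arrangeable order. At any time, for $x\in W_i$, let $P(x)$ be the set of earlier neighbours of $x$ that have been embedded. Let $C(x)$ be the common neighbourhood of their images in $V_i$, and put
$$\rho(x)=\prod_{y\in P(x)}d_{i f(y)}\ge2^{-a}.$$
These objects stop changing once the turn of $x$ arrives. We maintain
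$$\big||C(x)\cap Y|-\rho(x)|Y|\big|\le|P(x)|\,\varepsilon L\qquad\text{for }Y\in\{V_i,Z_i\}.\tag{7}$$

A pair of distinct vertices $x,x'\in W_i$ is *spoiled* from the start if they have a common neighbour preceding both. There are at most $a\varepsilon L^2$ such pairs in $W_i$. Any other pair becomes spoiled, permanently, when it first violates
$$\big||C(x)\cap C(x')|-\rho(x)\rho(x')L\big|\le\big(|P(x)|+|P(x')|\big)\varepsilon L.$$

**Embedding one vertex.** Let $y\in W_j$ be next. If $C(y)\setminus Z_j$ has at least $cL$ unused vertices, they form the *pool* of $y$. Otherwise, declare $y$ *exceptional*, and let its pool consist of the unused vertices of $C(y)\cap Z_j$. We stop as soon as $\lceil cL\rceil$ vertices of one set $W_i$ have been declared exceptional. Until then every pool has at least $cL$ vertices, since (7) gives
$$|C(y)\cap Z_j|\ge2^{-a}\eta L/3-a\varepsilon L\ge2cL.$$

Consider a uniformly random image for $y$ from its pool. As $x$ ranges over the later neighbours of $y$, the pair $(f(x),P(x))$ takes at most $D2^a$ values, by arrangeability. By (R), the probability that (7) is violated is at most $4D2^a\varepsilon/c<1/2$.

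Let $n_i(y)$ be the number of later neighbours of $y$ in $W_i$. An unspoiled pair $x,x'$ is affected only if exactly one of its members is a later neighbour of $y$. By (R) applied to $C(x)\cap C(x')$, it then becomes spoiled with probability at most $2\varepsilon/c$. At most $n_i(y)L$ pairs in $W_i$ are affected, and $n_i(y)>0$ for at most $D$ values of $i$. By Markov's inequality, with probability at least $1/2$ every $W_i$ gains at most
$$(4D\varepsilon/c)\,n_i(y)L$$
spoiled pairs. Fix an image for which this bound and (7) both hold.

Since $\sum_yn_i(y)\le aL$, no $W_i$ ever contains more than $\varepsilon'L^2$ spoiled pairs, where $\varepsilon'=a\varepsilon(1+4D/c)$.

**The process does not stop early.** Suppose it stops with a set $X\subseteq W_i$ of $\lceil cL\rceil$ exceptional vertices. Let $F$ be the set of unused vertices in $V_i\setminus Z_i$, so $|F|\ge\eta L/2$. Each $x\in X$ satisfies $|C(x)\cap F|<cL$, whereas $\rho(x)|F|\ge4cL$.

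Define functions on $V_i$ by $g_x=\mathbf 1_{C(x)}-\rho(x)$ and $g=\sum_{x\in X}g_x$. Then $\sum_{v\in F}g(v)\le-3cL|X|$, so Cauchy–Schwarz gives
$$\|g\|_2^2\ge9c^4L^3.$$
On the other hand, $\langle g_x,g_{x'}\rangle\le L$ always. For an unspoiled pair of distinct vertices, its defining estimate and (7) give $\langle g_x,g_{x'}\rangle\le4a\varepsilon L$. Hence
$$\|g\|_2^2\le(4a\varepsilon+2\varepsilon')L^3+L^2.$$
This is a contradiction for small $\varepsilon$ and large $L$. So the process embeds all of $H$. ∎

## 6. Proofs of the theorems

*Proof of Theorem 2.* Put $\theta=1/(pq)$, and choose $0<\eta<\theta$ so that
$$1+\eta\le(1-\eta)^2(\theta-\eta)(pq+\gamma).$$
Take $\varepsilon\le\eta$ small enough for Lemma 5, and for Lemma 7 with $D=\max\{p,q\}+2$. Take $k_0$ from Lemma 5 and $K$ from the regularity lemma. Choose $\beta\le\varepsilon(1-\varepsilon)/(2K)$ small enough for Lemma 6 with both $p$ and $q$. Finally, take $m_0$ large.

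Apply the regularity lemma to the red graph, obtaining $k$ clusters of size $L$. A pair that is regular in red is also regular in blue. Let $\Gamma$ be the graph of regular pairs, with each edge given a colour of density at least $1/2$. By Lemma 5, $\Gamma$ has a flexible component with $\nu\ge(\theta-\eta)k$. Suppose it is red; the blue case is symmetric.

Let $H$ be $a$-arrangeable and $(p,\beta)$-splittable, with at most $pm$ vertices. Lemma 6 gives a homomorphism $f$ from $H$ to the red subgraph of $\Gamma$ with $|f(N_H(y))|\le D$ and
$$|f^{-1}(i)|\le\frac{(1+\eta)m}{(\theta-\eta)k}\le(1-\eta)^2\frac Nk\le(1-\eta)L.$$
Also $\Delta(H)\le2\beta N\le\varepsilon L$. Lemma 7 gives a red copy of $H$. ∎

**Lemma 8.** *Let $0<\beta<1$ and $n\ge1/\beta$. Let $H$ be an $n$-vertex graph of bandwidth $b\le\beta^3n/12$. Suppose $H$ has a proper colouring with colours $0,\dots,p$ in which at most $\beta n/2$ vertices lie within distance $1/\beta$ of colour class $0$. Then $H$ is $(p,\beta)$-splittable.*

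*Proof.* Cut the bandwidth order into intervals of length $\lfloor\beta n\rfloor$, the last possibly shorter. There are at most $2/\beta$ cuts. Let $S$ consist of colour class $0$ and the last $b$ vertices before each cut. Every component of $H-S$ lies in one interval. The number of vertices within distance $1/\beta$ of $S$ is at most
$$\frac{\beta n}2+\frac2\beta\Big(b+\frac{2b}\beta\Big)\le\beta n.\qquad∎$$

*Proof of Theorem 1.* The case $\chi(H)=1$ is trivial. Otherwise $p=\chi(H)$ is one of $2,\dots,a+1$. Apply Lemma 8 with colour $0$ unused, and then Theorem 2 with $q=p$, $m=\lceil n/p\rceil$ and the same $\gamma$. If the bandwidth is a small enough multiple of $n$ and $n$ is large, we obtain $R(H)\le\lceil(p^2+\gamma)m\rceil\le(p+\gamma)n$. ∎

## 7. Sharpness and consequences

The following construction adapts the diagonal one in [1].

**Proposition 9.** *For integers $p,q\ge3$ and $m\ge1$,*
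$$R(P_{pm}^{p-1},P_{qm}^{q-1})\ge pqm-p-q+2.$$

*Proof.* Take red cliques $A_1,\dots,A_{q-1}$ joined to each other in blue, and blue cliques $B_1,\dots,B_{p-1}$ joined to each other in red. Join $A_i$ to $B_j$ in red if $i+j$ is even, and in blue otherwise. Add a set $Z$, coloured arbitrarily inside, joined in blue to every $A_i$ and in red to every $B_j$.

Let $d_i\le p-2$ be the number of sets $B_j$ joined to $A_i$ in red. Let $e_j\le q-2$ be the number of sets $A_i$ joined to $B_j$ in blue. Choose the sizes
$$|A_i|=(p-d_i)m-1,\qquad|B_j|=(q-e_j)m-1,\qquad|Z|=m-1.$$
Since $\sum d_i+\sum e_j=(p-1)(q-1)$, there are $pqm-p-q+1$ vertices in total.

Suppose there is a red $P_{pm}^{p-1}$. A red $K_p$ meeting $A_i$ has at least $p-d_i\ge2$ vertices in $A_i$. So if the copy meets $A_i$, then every set of $p$ consecutive vertices of the copy has at least $p-d_i$ vertices in $A_i$. There are $m$ disjoint such sets, contradicting the size of $A_i$.

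The copy therefore lies in $Z\cup\bigcup_jB_j$. Every red $K_p$ there meets $Z$, contradicting $|Z|<m$. The blue case is symmetric. ∎

*Proof of Corollary 3.* The lower bounds in (a) and (b) follow from Proposition 9 and monotonicity. The graph $P_n^k$ is $(k+1)$-colourable and has bounded degree and bandwidth. So Lemma 8 and Theorem 2 give the upper bounds for path powers.

The graph $C_n^k$ has maximum degree and bandwidth at most $2k$. For large $n$, write $n=(k+1)s+j$ with $0\le j\le k\le s$. Colour around the cycle with $j$ copies of the word $0,1,\dots,k+1$, followed by $s-j$ copies of $1,\dots,k+1$. This colouring is proper and uses colour $0$ at most $k$ times. Lemma 8 and Theorem 2 with $p=q=k+1$ complete the proof of (a).

For (c), planar graphs are 4-colourable and 10-arrangeable [11]. Those with maximum degree at most $\Delta$, where $\Delta\ge4$, have bandwidth at most $15n/\log_\Delta n$ [4]. This is $o(n)$ when $\Delta=n^{o(1)}$, so Theorem 1 applies. Almost all planar graphs have maximum degree $O(\log n)$ [15]. Finally, $P_n^3$ has maximum degree at most $6$, and it is planar because it is built by repeatedly inserting a vertex into a triangular face. So (a) shows that the constant $4$ is optimal.

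The first part of (d) follows from Theorem 1 and Brooks's theorem. For the second part, give the small class colour $0$. Since the degree is bounded, only $o(n)$ vertices lie within any fixed distance of it. Lemma 8 and Theorem 2 with $p=q=\chi(H)-1$ give the upper bound. The lower bound is the Chvátal–Harary colouring: $\chi(H)-1$ red cliques of order $n-1$, joined to each other in blue. ∎
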